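\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\mbA}{\mathbb{A}}
\newcommand{\mbQ}{\mathbb{Q}}
\newcommand{\mbR}{\mathbb{R}}
\newcommand{\mbZ}{\mathbb{Z}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\mcH}{\mathcal{H}}
\newcommand{\mcO}{\mathcal{O}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Siu's theorem on Berkovich spaces}
\author{Claude}
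\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the upper level sets of the Lelong numbers of a closed positive current on a Berkovich space are Zariski closed. This holds in every bidimension, on singular spaces, and over algebraically closed nontrivially valued fields of any characteristic. We deduce a Siu decomposition and a characterization of the currents of integration along analytic cycles. The role of the complex $L^2$-estimates is played by potential theory on curves together with uniform bounds on symbolic powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a Berkovich curve, it is easy to see which part of a positive current comes from a divisor. Let $k$ be an algebraically closed, complete and nontrivially valued non-archimedean field, and let $C/k$ be a smooth curve. A positive $(1,1)$-current on $C$ is a Radon measure $\mu$, which we may write as
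\begin{equation}\label{eq:intro}
\mu=\sum_{x\in C(k)}\mu(\{x\})\,\delta_x+\mu_0 .
\end{equation}
For every $c>0$, the $k$-points of mass at least $c$ form a locally finite, and hence Zariski closed, subset.

Chambert-Loir--Ducros \cite{CLD} have defined currents on Berkovich spaces of any dimension. Every effective cycle $Z$ has a closed positive current of integration $\delta_Z$. The Poincar\'e--Lelong formulas of \cite{CLD}, Gubler--K\"unnemann \cite{GK} and Mihatsch \cite[Thm.~1.7]{Mih} express $\delta_Z$ through equations for $Z$, and \cite[Thm.~1.8]{Mih} turns intersection numbers into integrals. All these results pass from cycles to currents. In complex geometry, the way back is provided by the theorem of Siu \cite{Siu}, which extracts analytic subvarieties from an arbitrary closed positive current. The aim of this article is to prove its non-archimedean counterpart.

The complex proofs use convolution, integral kernels and $L^2$-estimates, none of which is available here. There is also a new phenomenon. If $C$ is proper with good reduction $\wt C$, then weighting the residue discs by any homomorphism $\mathrm{Pic}(\wt C)\to\mbR$ gives a closed $(0,0)$-current, which need not be constant (compare \cite{Jell}). One step of our proof is to show that positivity excludes such behavior.

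The closest earlier works that we know are the following. Hamidine \cite{Ham} studies King's formula for currents on Berkovich spaces that are built from divisors. Burgos Gil--Gubler--Jell--K\"unnemann \cite{BGJK} compare closed positive currents on tropical and on complex toric varieties. Boucksom--Favre--Jonsson \cite{BFJ} use multiplier ideals in residue characteristic $0$ to study psh functions, which are by definition limits of model functions. Local theories of psh functions are due to Chambert-Loir--Ducros \cite{CLD}, Gubler--Rabinoff \cite{GR} and Wu \cite{Wu}. We are not aware of a previous analyticity theorem for general currents in dimension $\geq 2$, even for bidegree $(1,1)$.

\subsection{Analyticity}
Let $X$ be a Hausdorff $k$-analytic space with $\partial X=\emptyset$. Let $T$ be a closed current of bidimension $(p,p)$ on $X$ that is \emph{weakly positive}. This condition is recalled in \S\ref{ss:currents}; it follows from each of the positivity notions in \cite{CLD}. Given $x\in X(k)$ and generators $f=(f_1,\ldots,f_n)$ of its maximal ideal, the \emph{Lelong number} of $T$ in $x$ is
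$$\nu(T,x)=\lim_{r\to0}\int_{|f|\leq r}\big(d'd''\log\max\{|f|,r\}\big)^p\wedge T .$$
Here $|f|=\max|f_i|$ and the integral is taken near $x$.

\begin{thm}[cf. Thm. \ref{thm:siu}]\label{thm:intro_siu}
For every $c>0$, the points $x\in X(k)$ with $\nu(T,x)\geq c$ are the $k$-points of a Zariski closed subset $E_c(T)\subseteq X$ of dimension $\leq p$.
\end{thm}

This leads to the following generalization of \eqref{eq:intro}.

\begin{thm}[cf. Thm. \ref{thm:decomposition}]
There is a unique decomposition
$$T=\sum_Z\lambda_Z\,\delta_Z+T_0,\qquad \lambda_Z\geq 0,$$
where $Z$ runs through the irreducible Zariski closed subsets of dimension $p$, and where $T_0$ is closed and weakly positive with $\dim E_c(T_0)<p$ for all $c>0$.
\end{thm}

We also obtain a criterion in the spirit of King's theorem \cite{King}.

\begin{cor}[cf. Cor. \ref{cor:king}]
A closed positive current $T$ is the current of integration of an effective cycle with real coefficients if and only if, locally on $X$, there is some $c>0$ such that the $k$-points with $\nu(T,x)\geq c$ are dense in $\Supp T$.
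\end{cor}

\subsection{Construction of Analytic Functions}
Thm. \ref{thm:intro_siu} comes from an existence theorem for analytic functions, analogous to those of Bombieri \cite{Bom} and Skoda \cite{Sko}. Assume that $X$ is an open polydisc of radius $>1$ with coordinates $z$. For $|x|<1$ and $r<1$, put $G=\log\max\{|z-x|,r\}$ and
$$N(T,x,r)=-\int_{|z|<1}G\,(d'd''G)^p\wedge T .$$
If $p=n-1$, then this is a truncated pairing of $T$ with the Green $\delta$-form of the point $x$ from \cite{Mih}.

\begin{thm}[cf. Thm. \ref{thm:bombieri}]\label{thm:intro_bombieri}
Given $x$ and $r$ as above, $c,\eps>0$ and $m\geq1$, there is a power series $f\in\mcO_k[\![z]\!]$ that vanishes to order $\geq m$ in every $k$-point of $\{|z|<1\}$ with Lelong number $\geq c$, and such that
$$\log\sup_{|z-x|\leq r}|f|\ \geq\ -\frac{m+p}{c}\,N(T,x,r)-\eps .$$
\end{thm}

The proof has three parts. In \S2, we extend $T$ to a larger field by an ultralimit and project it generically, which reduces us to $p=n-1$. In \S3, we show that $-N(T,\cdot,r)$ is then subharmonic on every algebraic curve. This is the core of the article. In \S4, we compare this function with the ideals of finite point sets along a chain of curves.

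The last part uses three known ideas. The chain imitates an estimate of B\l ocki \cite{Blo}. Its error term is controlled by the equality of volume and multiplicity, as in the work of Rashkovskii--Thomas \cite{RT} on complex Green functions. Finally, we pass from large to fixed vanishing orders with the symbolic power theorem of \cite{ELS,HH,MS,Mur}, whose mixed characteristic case rests on perfectoid methods. Harbourne--Huneke \cite{HaHu} used this theorem in a similar way to recover the bounds of Waldschmidt and Skoda for points in projective space.

\section{Numerical Currents}

The field $k$ is as in the introduction, with valuation ring $\mcO=\mcO_k$ and residue field $\wt k$. Radii lie in $|k^\times|$ and additive constants in $\log|k^\times|$, unless they are variables of integration. We write $U^n(R)=\{|z|<R\}$ and $D(x,r)=\{|z-x|\leq r\}$ for Berkovich polydiscs, as well as $u_+=\max\{u,0\}$ and $u_-=u_+-u$. A property holds for \emph{general} $b\in\mcO^N$ if it holds whenever the reduction of $b$ lies in a suitable dense Zariski open set.

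\subsection{Weakly Positive Currents}\label{ss:currents}
Let $X$ be a Hausdorff $k$-analytic space with $\partial X=\emptyset$. An \emph{elementary form} is a form
$$\chi\ d'x_1\wedge d''x_1\wedge\ldots\wedge d'x_p\wedge d''x_p,\qquad x_i=\log|f_i|,$$
where the $f_i$ are invertible on an open subset and $\chi\geq0$ is smooth with compact support in that subset. A current $T$ of bidimension $(p,p)$ is \emph{weakly positive} if it is symmetric and nonnegative on elementary forms. It is \emph{closed} if $d'T=d''T=0$.

Call a function \emph{convex} if it is locally a uniform limit of functions $\phi(\log|f_1|,\ldots,\log|f_r|)$ with invertible $f_i$ and smooth convex $\phi$. For closed weakly positive $T$ and convex $u_i$, the Bedford--Taylor construction of \cite{CLD} gives a positive Radon measure
$$T(u_1,\ldots,u_p):=d'd''u_1\wedge\ldots\wedge d'd''u_p\wedge T .$$
It is local, and weakly continuous under locally uniform convergence of the $u_i$. The construction needs two facts about the smooth case. The first is positivity, which holds because a positive definite Hessian is locally a combination of squares of integral linear forms with positive smooth coefficients. The second is the identity $\int v\,T(u,\ldots)=\int u\,T(v,\ldots)$ for compactly supported $v$, which holds because $T$ is closed and symmetric.

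Every point of $X$ has an open neighborhood with a closed immersion into some $U^n(R)$, $R>1$, that takes the point into $U^n(1)$, cf. \cite[\S2.5]{Ber}. We may take $n>p$, and we may include multiples of finitely many given functions among the coordinates. The pushforward of $T$ is again closed and weakly positive. Local questions are thereby reduced to polydiscs.

\subsection{Definition and First Properties}
Fix $U=U^n(R)$. Let $\mcP$ be the set of functions on $U$ of the form
$$\lambda\log\max\{|f_0|,\ldots,|f_l|\},\qquad \lambda\in\mbQ_{>0},\ f_0\in k^\times,\ f_i\in k[z].$$
Such a function does not change under small perturbations of the $f_i$. In particular, we may allow power series that converge on $D(0,R)$, and every $u\in\mcP$ is invariant under all sufficiently small translations. The space $\mcD=\mcP-\mcP$ is a $\mbQ$-vector lattice that separates points. By Stone--Weierstrass, its subspace $\mcD_c$ of compactly supported functions is dense in $C^0_c(U)$. To \emph{truncate} $v\in\mcD$ means to replace it by $\max\{-\omega,\min\{v,\omega\}\}$, where $\omega\geq 0$ in $\mcD$ is large where we want to keep $v$ and zero where we want to remove it.

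\begin{defn}\label{def:numerical}
A \emph{numerical current} of dimension $p$ on $U$ is a symmetric $\mbQ$-multilinear map $T$ from $\mcD^p$ to signed Radon measures on $U$ with the following properties.
\begin{enumerate}
\item[(a)] $T(u_1,\ldots,u_p)\geq0$ if all $u_i$ lie in $\mcP$.
\item[(b)] $T(u_1,\ldots,u_p)$ vanishes on every open set on which $u_1=\log|f|$ for a polynomial $f$.
\item[(c)] $\int v\,T(u,u_2,\ldots,u_p)=\int u\,T(v,u_2,\ldots,u_p)$ for all $v\in\mcD_c$.
\end{enumerate}
Its support is the closure of the union of the supports of all these measures. We indicate repeated arguments by exponents.
\end{defn}

A closed weakly positive current defines a numerical current. To check (c), we may assume $v=v_1-v_2\geq0$ with $v_i\in\mcP$. Then $v=\max\{v_1,v_2\}-v_2$. Replacing the $v_i$ by smooth approximations, slightly lowering the first one and regularizing the maximum gives smooth approximations of $v$ with compact support, and (c) follows in the limit.

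\begin{lem}\label{lem:basic}
Let $T$ be a numerical current of dimension $p$.
\begin{enumerate}
\item Identity \textup{(c)} holds whenever $\Supp u\cap\Supp v\cap\Supp T$ is compact. If $u$ vanishes on $\Supp T$, then $T(u,\ldots)=0$.
\item If $u-u'\in\mcD_c$, then $T(u^p)-T(u'^p)$ has total mass $0$.
\item For compact $Q\subset U$, there is a constant $C$ with $T(u_1,\ldots,u_p)(Q)\leq C\prod\sup_U|u_i|$ for all $u_i\in\mcP$. Moreover, $T$ is weakly continuous for uniform convergence in $\mcP$.
\item $T(u^p)$ vanishes on every open set on which $u=\log\max\{|f_1|,\ldots,|f_p|\}$ for $p$ polynomials $f_i$.
\end{enumerate}
\end{lem}
\begin{proof}
For the first part of (1), truncate $v$ outside a large compact polydisc. By (b), this changes neither side of (c). The second part is immediate from (c). Statement (2) follows from (c) with a constant function.

For (3), take $\chi=\chi_1-\chi_2\in\mcD_c$ with $\chi_i\in\mcP$. Then (c) gives
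$$\Big|\int\chi\,T(u,u_2,\ldots)\Big|\leq\sup|u|\cdot T(\chi_1+\chi_2,u_2,\ldots)(\Supp\chi),\qquad u\in\mcD,\ u_i\in \mcP.$$
Both claims follow by applying this to one argument after the other.

In (4), we work locally and may assume all $f_i$ invertible, allowing repetitions. By (3), $T(u^p)$ is the limit of $T(u_1,\ldots,u_p)$ with $u_i=\max\{u,\log|f_i|+\eps\}$; here we first replace $u$ by $\log\max\{|f|,r\}$ for small $r$. Near every point, some $u_i$ equals $\log|f_i|+\eps$, so (b) applies.
\end{proof}

We will use the following operations. One may restrict $T$ to smaller polydiscs. For $u\in\mcP$, the contraction $T(u,-)$ is a numerical current of dimension $p-1$. If $\pi$ is a linear map of polydiscs that is proper on $\Supp T$, then $(\pi_*T)(u_1,\ldots)=\pi_*(T(u_1\circ\pi,\ldots))$ is a numerical current by (1).

Finally, we can regularize. For $\rho<R$, the abelian group $\{a\in k^n\mid |a|\leq\rho\}$ has an invariant mean. We define $T^\rho$ by applying it to the numbers $\int v\,T(u_1,\ldots,u_p)$ of the translates of $T$, which are bounded by (3). Then $T^\rho$ is a numerical current that is \emph{$\rho$-invariant}, meaning invariant under this group.

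\subsection{Lelong Numbers}
For $x\in U(k)$, put $G_{x,r}=\log\max\{|z-x|,r\}$ and
$$\nu(T,x,s):=T(G_{x,r}^p)\big(D(x,s)\big),\qquad r\leq s<R .$$
This is independent of $r$ by Lem. \ref{lem:basic} (2), hence increasing in $s$. Its limit for $s\to0$ is the Lelong number $\nu(T,x)$. From now on $R>1$. For $|x|<1$ and $r<1$, put
\begin{equation}\label{eq:N}
N(T,x,r):=\int (G_{x,r})_-\ T(G_{x,r}^p)=\int_r^1\nu(T,x,s)\,\frac{ds}{s}.
\end{equation}
This depends only on $T$ and $D(x,r)$, and $N(T,x,r)/\log(1/r)\to\nu(T,x)$ for $r\to0$. The next lemma is a case of Demailly's comparison theorem \cite[Ch.~III]{Dem}.

\begin{lem}\label{lem:comparison}
Let $f$ be a tuple of analytic functions on $D(x,s)$ with $f(x)=0$. Assume that $|f|>r$ on $\{s'\leq|z-x|\leq s\}$ for some $s'<s$, and put $H=\log\max\{|f|,r\}$. Then $T(H^p)(D(x,s'))\geq\nu(T,x)$.
\end{lem}
\begin{proof}
Let $0<\lambda<1$ be rational and put $H'=\max\{\log|f|,\lambda G_{x,t}-C\}$. For large $C$, we have $H'=H$ on the given shell. So $T(H^p)$ and $T(H'^p)$ have the same mass on $D(x,s')$. For small $t$, we have $H'=\lambda G_{x,t}-C$ near $D(x,t)$, so this mass is at least $\lambda^p\nu(T,x)$.
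\end{proof}

It follows that the Lelong numbers of a current on $X$ do not depend on the local embedding. Indeed, apply the lemma in one embedding to the tuple that consists of equations for $X$ and of lifts of the coordinates of the other embedding.

\subsection{Generic Projections}
Let $T$ be a numerical current of dimension $p$. For a Borel set $E$, let $\capa_T(E)$ be the supremum of $T(h_1,\ldots,h_p)(E)$ over all $h_i\in\mcP$ with $|h_i|\leq1$. The following lemma says that $T$ nearly misses a random intersection of $p+1$ hypersurfaces.

\begin{lem}\label{lem:random}
Fix a compact set $Q\subset U$, functions $v_0,\ldots,v_p\in\mcP$ and $\theta>0$. There is a constant $C$ with the following property. Let $u_0,\ldots,u_p$ be independent random elements of $\mcP$, each with finitely many values, such that $v_j-\theta\leq u_j\leq v_j$. Assume that for all $z\in U$ and all $j$, the probability of $u_j(z)<v_j(z)$ is at most $\eta$. Then the expected capacity of
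$$E=Q\cap\{u_j=v_j-\theta\text{ for all }j\}$$
is at most $C\eta$.
\end{lem}
\begin{proof}
Choose $e\geq0$ in $\mcP$ with $e=0$ on $Q$ and $e\geq\theta$ outside a compact set $Q'$. Put $A=e+\sum u_j$ and $B=\sum v_j-p\theta$. Then $A=B-\theta$ on $E$, and
$$\{A<B\}\subseteq Q'\cap\{u_j<v_j\text{ for all }j\}.$$
Let $h=h_1+\ldots+h_p$ with $h_i$ as in the definition of capacity. Fix a rational $\kappa>0$ with $\kappa p\leq\theta/4$. The function $A'=\max\{A,B-\theta/2+\kappa h\}$ equals its second argument near $E$. It equals $A$ outside a compact subset of $\{A<B\}$. By Lem. \ref{lem:basic} (2),
$$\kappa^p\,T(h_1,\ldots,h_p)(E)\leq T(A'^p)(\{A<B\})=T(A^p)(\{A<B\}).$$
Expand $T(A^p)$ by multilinearity. Each term has bounded mass on $Q'$ and omits some $u_j$. Its expected mass on $Q'\cap\{u_j<v_j\}$ is hence at most a constant times $\eta$.
\end{proof}

A \emph{grid} is a finite set $\Sigma\subset\mcO$ whose elements have distinct reductions. For a fixed nonzero polynomial over $\wt k$, the probability that it vanishes at the reduction of a random point of $\Sigma^N$ tends to $0$ for $|\Sigma|\to\infty$.

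\begin{prop}\label{prop:projection}
Let $T$ be a numerical current of dimension $p<n$ on $U^n(R)$. There are a complete algebraically closed extension $L/k$, a matrix $\ell\in M_{(p+1)\times n}(\mcO_L)$ whose entries have algebraically independent reductions over $\wt k$, and a numerical current $T'$ of dimension $p$ on $U^{p+1}_L(R)$ such that
$$N(T',\ell(x),r)=N(T,x,r)\qquad\text{for all }x\in U^n(1)(k),\ r<1.$$
\end{prop}
\begin{proof}
\emph{Step 1. An ultrafilter.} Let $x\in U^n(1)(k)$, $0<s<s'<R$ and $\theta>0$. For a matrix $\lambda\in M_{(p+1)\times n}(\mcO)$ with rows $\lambda_j$, put
$$E(\lambda)=\{s\leq|z-x|\leq s',\ \ |\lambda(z-x)|\leq e^{-\theta}|z-x|\}.$$
Choose the entries of $\lambda$ at random from a grid $\Sigma$. Lem. \ref{lem:random} applies with $\eta=1/|\Sigma|$ to
$$v_j=\log\max\{|z-x|,e^{-\theta}s\},\qquad u_j=\log\max\{|\lambda_j(z-x)|,e^{-\theta}|z-x|,e^{-\theta}s\}.$$
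So, for every $\eps>0$, the probability of $\capa_T E(\lambda)<\eps$ tends to $1$ for $|\Sigma|\to\infty$. Hence there is an ultrafilter $\mcU$ on the set of matrices that contains all sets $\{\capa_T E(\lambda)<\eps\}$, for all $(x,s,s',\theta,\eps)$, as well as all sets of general matrices.

\emph{Step 2. Base change.} Let $\ell$ be the tautological matrix over the ultrapower $k^{\mcU}$. The valuation of $k^\mcU$ restricts to the Gauss valuation on $k(\ell)$. So the algebraic closure $L_0\subseteq k^\mcU$ of $k(\ell)$ has value group $|k^\times|$. Let $L$ be its completion. Every function $u\in\mcD$ on $U_L$ can be written with coefficients in $L_0$. Choosing representatives for them gives functions $u^\lambda\in\mcD$ on $U$.

Identities, inequalities and support conditions for such functions can be checked on $L_0$-points, which are dense, and are then first order statements in the coefficients. By quantifier elimination for algebraically closed valued fields and \L o\'s's theorem, they pass to the $u^\lambda$ for $\mcU$-almost all $\lambda$. Together with Lem. \ref{lem:basic} (3), this shows that
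$$\int v\,T_L(u_1,\ldots,u_p):=\lim_\mcU\int v^\lambda\,T(u_1^\lambda,\ldots,u_p^\lambda),\qquad v\in\mcD_c,$$
is finite, well defined, multilinear, and nonnegative for $v\geq0$ and $u_i\in\mcP$. It thus defines Radon measures. Properties (b) and (c) pass to the limit in the same way, so $T_L$ is a numerical current. By construction, $N(T_L,x,r)=N(T,x,r)$ for $k$-points $x$.

\emph{Step 3. Projection.} By the choice of $\mcU$, the current $T_L$ vanishes on all the open sets $\{s<|z-x|<s',\ |\ell(z-x)|<e^{-\theta}|z-x|\}$. Therefore
$$|\ell(z-x)|=|z-x|\quad\text{on }\Supp T_L,\qquad x\in U^n(1)(k).$$
The case $x=0$ shows that $\ell$ is proper on $\Supp T_L$. The pushforward $T'=\ell_*T_L$ has the required property by Lem. \ref{lem:basic} (1).
\end{proof}

\section{Potentials}

\subsection{Traces on Curves}
We use Thuillier's subharmonic functions \cite{Thu}. Recall the following description, for an open subset $\Omega$ of a smooth projective curve that is a union of fibers of the retraction $\tau_\Gamma$ to a skeleton $\Gamma$. If $\psi$ is continuous and subharmonic on $\Omega$, then $\psi|_{\Gamma\cap\Omega}$ is convex on edges and its outgoing slopes have a nonnegative sum at every vertex. Conversely, a continuous function on $\Gamma\cap\Omega$ with these two properties pulls back to a subharmonic function. We call a function on $\Omega(k)$ continuous, or continuous and subharmonic, if it has such an extension to $\Omega$.

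Let $q:C\to C'$ be a nonconstant map of smooth connected algebraic curves and let $\Omega\subseteq C^{\mathrm{an}}$ be open. A \emph{branch} is a connected open subset $V\subseteq\Omega$ that is finite over $q(V)$. For a function $\psi$ on $\Omega(k)$, we write $\Tr_V\psi$ for its sum over the fibers of $V(k)\to q(V)(k)$, with multiplicities. Every $s\in\Omega$ has a neighborhood basis of branches $V$ in which it is the only preimage of $q(s)$. Let $d_s$ be their degree. If all traces of $\psi$ are continuous, then we extend $\psi$ to $\Omega$ by
\begin{equation}\label{eq:extension}
\psi(s):=d_s^{-1}\,(\Tr_V\psi)(q(s)).
\end{equation}

\begin{lem}\label{lem:trace}
Let $\psi:\Omega(k)\to\mbR$ be bounded and locally constant. Assume that $\Tr_V\psi$ is continuous and subharmonic for every branch $V$.
\begin{enumerate}
\item For every point $s\in\Omega$ of type \textup{(2)} and every tangent direction $v$ at $s$, the function \eqref{eq:extension} has a limit $\psi(v)$ when approaching $s$ along a segment in direction $v$.
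\item If $\psi(v)$ is independent of $v$ for each such $s$, then $\psi$ is continuous and subharmonic.
\end{enumerate}
\end{lem}
\begin{proof}
Extend $q$ to the projective models. By \cite[Thm.~A and \S5]{ABBR}, there is a cofinal family of skeletons $\Gamma=q^{-1}(\Gamma')$ such that $\Gamma\to\Gamma'$ is a finite harmonic morphism. The lemma is local, so we may assume that $\Omega$ is a union of fibers of all $\tau_\Gamma$.

The annulus over an open interval in an edge of $\Gamma\cap\Omega$ is a branch. So $\psi$ is convex on edges, and (1) follows from boundedness. Let now $V$ be the branch over a small star around a vertex $s$, and let $m_v$ be the dilation factor of $q$ in direction $v$. At distance $x$ from $q(s)$ in a direction $v'$ of $\Gamma'$, the trace equals
\begin{equation}\label{eq:star}
\sum_{v\mapsto v'}m_v\,\psi(s+(x/m_v)v),\qquad\text{where }\sum_{v\mapsto v'}m_v=d_s .
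\end{equation}
Under the hypothesis of (2), letting $x\to0$ shows $\psi(v)=\psi(s)$. Then \eqref{eq:star} also shows that $\psi$ and $\Tr_V\psi$ have the same sum of outgoing slopes. Hence $\psi\circ\tau_\Gamma$ is continuous and subharmonic.

By the maximum principle, these functions decrease as $\Gamma$ grows. Their limit is subharmonic, and we claim that it equals $\psi$. This is clear for points of type (2) and (3). Near a point of type (1), $\psi$ is constant. If $s$ has type (4), choose $V$ to be an open disc in which $s$ is the only preimage of $q(s)$. Each point on the path towards $s$ is then the only preimage of its image in $V$, so $\psi$ is continuous along this path. This proves the claim.

In particular, $\psi$ is upper semicontinuous. For $k$-points $x\to s$, the average of $\psi$ over the fiber of $x$ in a small branch tends to $\psi(s)$, while each term of this average has limit superior $\leq\psi(s)$. Thus $\psi(x)\to\psi(s)$. As this holds for all $s$ and as $k$-points are dense, $\psi$ is continuous.
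\end{proof}

\subsection{The Potential of an Invariant Current}
Our induction requires differences of numerical currents. Such a difference $T$ is called \emph{positive on} an open set $W$ if Def. \ref{def:numerical} (a) holds on $W$. By a \emph{curve} we mean a morphism $\gamma:C\to\mbA^n$ from a smooth connected affine curve over $k$, and we put $\Omega=\gamma^{-1}(U^n(1))$.

\begin{thm}\label{thm:potential}
Let $\rho<1$ and let $T$ be a difference of two $\rho$-invariant numerical currents of dimension $n-1$ on $U^n(R)$.
\begin{enumerate}
\item The function $\varphi_T(x):=-N(T,x,r)$ on $U^n(1)(k)$ is independent of $r\leq\rho$.
\item For every curve $\gamma$, the function $\varphi_T\circ\gamma$ is continuous on $\Omega$.
\item If $T$ is positive on $W$, then $\varphi_T\circ\gamma$ is subharmonic on $\Omega\cap\gamma^{-1}(W)$.
\end{enumerate}
\end{thm}

Note that $\varphi_T$ is $\rho$-invariant, and bounded by Lem. \ref{lem:basic} (3).

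\begin{proof}[Proof for $n=1$]
Here $T$ is a signed measure. A $\rho$-invariant positive measure gives no mass to an open disc of radius $\rho$, because a compact set contains infinitely many disjoint translates of that disc. This proves (1). It also shows that $\varphi_T$ is the logarithmic potential of $T|_{U^1(1)}$. Its Laplacian is $T$, and (3) follows because subharmonicity is stable under pullback.

For (2), we may assume $T\geq0$. Then $\varphi_T(x)=-\int_\rho^1m(x,s)\,ds/s$ for all $x\in U^1(1)$, where $m(x,s)$ is the mass of the closed disc of radius $s$ that contains $x$, or $0$ if there is no such disc. The discs of mass $\geq\eps$ span a tree with finitely many ends. Discarding the values $m(x,s)<\eps$ leaves a continuous function of the retraction to the closure of this tree, and changes $\varphi_T$ by at most $\eps\log(1/\rho)$.
\end{proof}

\begin{proof}[Proof for general $n$]
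Let $n=p+1\geq2$ and assume the theorem in dimension $p$. Write $z=(y,t)\in\mbA^p\times\mbA^1$ and $\pi(y,t)=y$. For $k$-points $(a,b)$ of $U^n(1)$, put
$$A_{a,r}=\log\max\{|y-a|,r\},\qquad B_{b,r}=\log\max\{|t-b|,r\}.$$
Their positive parts $A_1=\log\max\{|y|,1\}$ and $B_1=\log\max\{|t|,1\}$ do not depend on $(a,b,r)$.

\emph{Step 1. Slices.} Call $\chi\in\mcD$ \emph{vertical} if it vanishes on $\{|t|\geq R_1\}$ for some $R_1<R$. Write $\chi=K_1-K_2$ with $K_i\in\mcP$. Replacing $K_i$ by $\max\{K_i,M\log|t|-M'\}$ for suitable $M$ and $M'$, we may assume that both equal $M\log|t|-M'$ for $|t|$ close to $R$. Hence
$$T_\chi:=\pi_*T(\chi,-)\qquad\text{and}\qquad T_\infty:=\pi_*T(B_1,-)$$
are differences of $\rho'$-invariant numerical currents of dimension $p-1$ on $U^p(R)$, for some $\rho'\leq\rho$. We may take $\rho'=\rho$ for $T_\infty$ and for $\chi=B_1-B_{b,\rho}$.

Let $A=A_{a,r}=A_1-A_-$. Expanding the difference of powers and using Lem. \ref{lem:basic} (1), we obtain
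\begin{equation}\label{eq:slice_r}
\int\chi\,T(A^p)-\int\chi\,T(A_1^p)=-\sum_{j=0}^{p-1}\int A_-\,T(\chi,A^j,A_1^{p-1-j})=-N(T_\chi,a,r).
\end{equation}
Only the term $j=p-1$ survives because $A_1=0$ on $\{A_->0\}$. By induction, \eqref{eq:slice_r} is independent of $r$ for small $r$. So the measures $t_*T(A_{a,r}^p)$ have a weak limit $\mu_a$ on $U^1(R)$. By Lem. \ref{lem:basic} (4), $T(A^p)$ is supported on $\{|y-a|\leq r\}$, where $\chi(y,t)=\chi(a,t)$ for small $r$. Thus
\begin{equation}\label{eq:slice}
\int\chi(a,t)\,d\mu_a(t)=\varphi_{T_\chi}(a)+\text{const}
\end{equation}
with a constant that is independent of $a$. Applying this to the two numerical currents that make up $T$, we see that $|\mu_a|$ has bounded mass on $\{|t|\leq1\}$.

\emph{Step 2. A formula for $N$.} Let $B=B_{b,r}$ and $G=\max\{A,B\}=G_{(a,b),r}$. For $0\leq j\leq p-1$,
$$\int G_-\,T(G-A,G^j,A^{p-1-j})=\int(G-A)\,T(G_+-G,G^j,A^{p-1-j}).$$
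On the open set $\{G>A\}$, we have $G=\log|t-b|$ and $G_+=B_1$. So the right hand side vanishes for $j\geq1$. For $j=0$, it equals $\int A_-\,T(B_1,A^{p-1})$, because $G-A=A_-$ on $\{|t|=1\}$. Moreover, $G=B$ on the support of $T(A^p)$. Summing over $j$ gives
\begin{equation}\label{eq:N_formula}
N(T,(a,b),r)=\int(B_1-B_{b,r})\,T(A_{a,r}^p)+N(T_\infty,a,r).
\end{equation}
The measure $t_*T(A^p)$ is a difference of $\rho$-invariant positive measures, so it vanishes on open discs of radius $\rho$. For $r\leq\rho$, we may therefore replace $B_{b,r}$ by $B_{b,\rho}$. Now (1) follows from \eqref{eq:slice_r} and the induction hypothesis.

For real $\sigma<0$, define
$$\Phi(a,b;\sigma)=\int\big(\max\{\log|t-b|,\sigma\}-B_1\big)\,d\mu_a(t)+\varphi_{T_\infty}(a).$$
This function is $\rho$-invariant in $(a,b)$ and uniformly Lipschitz in $\sigma$. By \eqref{eq:N_formula}, it satisfies
\begin{equation}\label{eq:Phi}
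\Phi(a,b;\sigma)=\begin{cases}\varphi_T(a,b)&\text{if }\sigma\leq\log\rho,\\ \Phi(a,0;\sigma)&\text{if }\sigma\geq\log|b|.\end{cases}
\end{equation}

Let now $\gamma=(\gamma',\beta)$ be a nonconstant curve and put $\psi=\varphi_T\circ\gamma$. After permuting the coordinates, we may assume that $\gamma'$ is nonconstant. Write $\gamma'=\iota\circ q$, where $\iota:C'\to\mbA^p$ is the normalization of the closure of the image.

\emph{Step 3. Let $V$ be a branch and let $g\in\mcO(V)^\times$ satisfy $|g|<1$. Then $\Tr_V\Phi(\gamma;\log|g|)$ is continuous. It is subharmonic if $T$ is positive. If $T$ is only positive on an open set $W\supseteq\gamma(V)$, then $\Tr_V\psi$ is still subharmonic.}

These statements are local near a point $s'\in q(V)$. The traces are locally constant on $k$-points, so we may assume that $s'$ is not a $k$-point. Then $\mcH(s')=\mcH(\iota(s'))$. Let $d$ be the degree of $V$ and write, with an indeterminate $\xi$,
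$$\mathrm{Norm}_{V/q(V)}(t-\beta+g\xi)=\sum_{j=0}^dH_j\xi^j,\qquad H_j\in\mcO(q(V))[t].$$
By Gauss's lemma, on each fiber,
$$K:=\log\max_j|H_j|=\sum_s\log\max\{|t-\beta(s)|,|g(s)|\},$$
where $s$ runs through that fiber of $V$. The polynomial $H_0$ is monic of degree $d$, the other $H_j$ have smaller degree, all remaining coefficients have absolute value $<1$, and $H_d$ is a unit. Replace these remaining coefficients by rational functions of $y$ that approximate them well enough in $s'$. This does not change $K$ near $s'$, and it extends $K$ to $W'\times U^1(R)$ for a neighborhood $W'$ of $\iota(s')$ in $U^p(1)$. There, $K$ differs from an element of $\mcP$ by $\log|f(y)|$ for a polynomial $f$, and $K=dB_1$ on $\{|t|\geq1\}$. By truncation, $K-dB_1$ agrees over $W'$ with a vertical function $\chi$. Now \eqref{eq:slice} gives, near $s'$,
$$\Tr_V\Phi(\gamma;\log|g|)=\varphi_{T_\chi+dT_\infty}\circ\iota+\text{const}.$$
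Over $W'$, we have $T_\chi+dT_\infty=\pi_*T(K,-)$, which is positive if $T$ is. The induction hypothesis implies the first two statements.

For the last one, \eqref{eq:Phi} allows us to take for $g$ any sufficiently small constant. Outside the set $\{|H_0|\leq|g|R^d\}$, we have $K=\log|H_0|$ and hence $T(K,-)=0$. Before the approximation, the zeros of $H_0$ over $\iota(s')$ are points of $\gamma(V)$. By compactness, the above set lies in $W$ once $g$, the approximation error and $W'$ are small enough. So $\pi_*T(K,-)$ is again positive on $W'$.

\emph{Step 4. Proof of (2).} We may assume $T$ positive. By Step 3, Lem. \ref{lem:trace} applies to $\psi$. Let $s\in\Omega$ be a point of type (2). Its tangent directions are the closed points of the smooth projective residue curve $\wt C$ at $s$. We claim that
\begin{equation}\label{eq:reciprocity}
\sum_v\mathrm{ord}_v(\wt h)\,\psi(v)=0\qquad\text{for all }\wt h\in\wt k(\wt C)^\times .
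\end{equation}
Lift $\wt h$ to a rational function $h$ on $C$ and put $w=\log|h|$. Choose $\Gamma\to\Gamma'$ as in the proof of Lem. \ref{lem:trace} such that, on the branch $V$ over a small star around $s$, the function $h$ is invertible and $w$ factors through the star. Its slopes are $n_v=-\mathrm{ord}_v(\wt h)$. Fix $\sigma_0<\sigma_1<0$ with $\sigma_0\leq\log\rho$ and $\sigma_1>\log|\beta(s)|$, and put
$$\Theta=\int_{\sigma_0}^{\sigma_1}\Phi(\gamma;\sigma)\,d\sigma,\qquad\Lambda=\Phi(\gamma;\sigma_1)-\Phi(\gamma;\sigma_0).$$
Let $\lambda\in\mbZ$. After shrinking the star, we have $\sigma_1+\lambda w<0$ on $V$ and
\begin{equation}\label{eq:variation}
\int_{\sigma_0}^{\sigma_1}\Phi(\gamma;\sigma+\lambda w)\,d\sigma=\Theta+\lambda w\Lambda+O(\lambda^2w^2).
\end{equation}
Both integrals are uniform limits of Riemann sums. By Step 3, the traces of $\Theta$ and of the left hand side of \eqref{eq:variation} are thus continuous and subharmonic. By \eqref{eq:Phi}, \eqref{eq:slice} and the induction hypothesis, $\Phi(\gamma;\sigma_1)$ is the pullback of a continuous function on $C'$ near $s$. So $\Lambda(v)=\text{const}-\psi(v)$. Taking the sum of the outgoing slopes along $\Gamma'$ in the trace of \eqref{eq:variation}, and using \eqref{eq:star}, we get
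$$\big(\text{sum of the slopes of }\Tr_V\Theta\big)+\lambda\sum_vn_v\Lambda(v)\ \geq\ 0 .$$
The first term is finite and independent of $\lambda$. Hence $\sum n_v\Lambda(v)=0$, which is \eqref{eq:reciprocity} because $\sum n_v=0$.

Let $v_1,v_2$ be two directions and let $\mathsf g$ be the genus of $\wt C$. By Riemann--Roch, $j(v_1-v_2)+\mathsf gv_2$ is linearly equivalent to an effective divisor of degree $\mathsf g$, for every $j\geq 1$. So \eqref{eq:reciprocity} implies $j\,|\psi(v_1)-\psi(v_2)|\leq2\mathsf g\sup|\psi|$. Thus $\psi(v_1)=\psi(v_2)$, and $\psi$ is continuous by Lem. \ref{lem:trace}.

\emph{Step 5. Proof of (3).} Apply Lem. \ref{lem:trace} on $\Omega\cap\gamma^{-1}(W)$. Its hypotheses hold by the last statement of Step 3 and by the continuity of $\psi$.
\end{proof}

\begin{cor}\label{cor:potential}
Let $T$ be any numerical current of dimension $n-1$ on $U^n(R)$, let $\rho<1$ and put $\varphi=-N(T,\cdot,\rho)$.
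\begin{enumerate}
\item The function $\varphi\circ\gamma$ is continuous and subharmonic for every curve $\gamma$.
\item Let $x_0\in U^n(1)(k)$, let $\varpi\in k$ satisfy $\rho\leq r=|\varpi|<1$ and let $\eps>0$. The reductions of those $\alpha\in\mcO^n$ with $\varphi(x_0+\varpi\alpha)\geq-N(T,x_0,r)-\eps$ are Zariski dense.
\end{enumerate}
\end{cor}
\begin{proof}
We have $\varphi=\varphi_{T^\rho}$, which gives (1). For (2), note that $\varphi\leq-N(T,x_0,r)$ on $D(x_0,r)(k)$. By Thm. \ref{thm:potential} (1), the mean of $\varphi$ over this set is
$$-N(T^r,x_0,\rho)=-N(T^r,x_0,r)=-N(T,x_0,r).$$
So the set of $\alpha$ in question has mean $1$. On the other hand, a proper subvariety of $\wt k^n$ has mean $0$. This follows by induction on its dimension, since a proper irreducible subvariety has infinitely many translates that meet pairwise in smaller dimension.
\end{proof}

\section{Construction of Analytic Functions}

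For a finite nonempty set $S\subset U^n(1)(k)$, let $I_m=I_m(S)\subset\mcO[z]$ be the ideal of polynomials that vanish to order $\geq m$ on $S$. We write $\|f\|_{x,r}$ for the supremum of $|f|$ on $D(x,r)$ and $\|I\|_{x,r}=\sup_{f\in I}\|f\|_{x,r}$.

\subsection{Large Vanishing Orders}

\begin{prop}\label{prop:schwarz}
Let $T$ be a numerical current of dimension $n-1$ on $U^n(R)$ with $\nu(T,x)>c>0$ for all $x\in S$. Then, for all $x_0\in U^n(1)(k)$ and $r<1$,
$$\liminf_{m\to\infty}\ \frac cm\log\|I_m\|_{x_0,r}\ \geq\ -N(T,x_0,r).$$
\end{prop}
\begin{proof}
\emph{Step 1. Multiplicities.} The $\mcO$-module $\mcO[z]/I_m$ is finitely generated and torsion free, hence free of rank $|S|\binom{m+n-1}{n}$. So the reduction $\wt I_m\subset\wt k[z]$ has this colength, and it is supported at the origin. The $\wt I_m$ form a graded family. For such a family, the Hilbert--Samuel multiplicities satisfy $\lim e(\wt I_m)/m^n=\limsup n!\,\mathrm{colength}(\wt I_m)/m^n$ by \cite{Mus}. Thus
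\begin{equation}\label{eq:volume}
e(\wt I_m)-|S|m^n=o(m^n).
\end{equation}

\emph{Step 2. The function $w$.} Let $x\in S$ and $\rho\leq s=|z-x|$ for a $k$-point $z$. Then $N(T,z,\rho)\geq N(T,x,s)\geq\nu(T,x)\log(1/s)$. We may therefore fix $\rho<\rho'<r$ such that $\varphi=-N(T,\cdot,\rho)$ satisfies
$$\varphi\leq u_0:=c\sum_{x\in S}\log|z-x|\qquad\text{whenever }\rho\leq\mathrm{dist}(z,S)\leq\rho'.$$
Given $m$, choose $f_1,\ldots,f_l\in I_m$ that include generators of $\prod_{x\in S}(z-x)^m$ and whose reductions generate $\wt I_m$. Put $u=(c/m)\log\max|f_i|$, so that $u_0\leq u\leq0$ on $U^n(1)$. Fix $\eps>0$ and define $w$ on $k^n$ by
$$w=\begin{cases}(\varphi-u-\eps)_+&\text{if }|z|<1\text{ and }\mathrm{dist}(z,S)\geq\rho,\\0&\text{otherwise.}\end{cases}$$
It vanishes for $\mathrm{dist}(z,S)\leq\rho'$ and for $|z|$ close to $1$. It is bounded by $M=c|S|\log(1/\rho)$, independently of $m$.

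\emph{Step 3. Let $C$ be the normalization of an integral curve in $\mbA^n$. Let $P\in\mcO[z]$ be nonzero on $C$, let $i\geq1$ and $\eps'>0$. For general $b\in\mcO^l$, the function $F=\sum b_jf_j$ has the following property. If $|P|\geq r$ on $\dv(F|_C)$, then}
\begin{equation}\label{eq:blocki}
\sum_{x\in\dv(P|_C)}w(x)^{i+1}\ \leq\ \eps'+(i+1)\,\frac{c\log(1/r)}{m}\sum_{x\in\dv(F|_C)}w(x)^i .
\end{equation}

By Cor. \ref{cor:potential}, $w$ extends to a continuous function on $C^{\mathrm{an}}$ with compact support in $\Omega$. It is constant near every $k$-point. So the left hand side equals $\int w^{i+1}\Delta g$, where $g=\max\{\log|P|,-M'\}$ for large $M'$ and where $\Delta$ is the sum of outgoing slopes. Choose a skeleton $\Gamma$ such that $\Omega$ and the preimages of the balls in Step 2 are unions of fibers of $\tau_\Gamma$. We also require that, on $\Omega$, the function $g$ factors through $\Gamma$, and that $u$ does so outside the balls of radius $\rho$. As $\varphi$ is subharmonic and $x\mapsto x_+^{i+1}$ is convex, increasing and $C^1$, the restriction to $\Gamma\cap\Omega$ satisfies $\Delta(w^{i+1})\geq-(i+1)w^i\Delta u$. Since $g\leq0$ on $\Omega$, Green's formula on $\Gamma$ gives
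$$\int w^{i+1}\Delta g=\int_\Gamma g\,\Delta(w^{i+1}|_\Gamma)\leq(i+1)\int(-g)\,w^i\,\Delta u .$$
Approximate $(-g)w^i$ uniformly by a piecewise linear function $\xi$ with compact support away from $S$. For general $b$, we have $|F|=\max|f_j|$ on the finite support of $\Delta\xi$. Then
$$\int\xi\,\Delta u=\int u\,\Delta\xi=\frac cm\sum_{x\in\dv(F|_C)}\xi(x).$$
The degree of $\dv(F|_C)$ is bounded independently of $b$, and $-g\leq\log(1/r)$ on this divisor by assumption. This proves \eqref{eq:blocki}.

\emph{Step 4. A chain of curves.} Let $|\varpi|=r$. Given parameters $\alpha\in\mcO^n$ and $b_1,\ldots,b_n\in\mcO^l$, put $a=x_0+\varpi\alpha$, $P_j=z_j-a_j$ and $F_j=\sum_ib_{ji}f_i$. Consider
$$Z_j=V(F_1,\ldots,F_j,P_{j+1},\ldots,P_n),\qquad C_j=V(F_1,\ldots,F_{j-1},P_{j+1},\ldots,P_n).$$
We claim that for general parameters, $\dim Z_j\leq0$, $\dim C_j\leq1$, and $|P_j|\geq r$ on $Z_j$. These conditions hold for parameters in an extension of $k$ with algebraically independent reductions: the first two because $V(f_1,\ldots,f_l)=S$ is finite, the third because $Z_j$ does not depend on $\alpha_j$. By quantifier elimination, they amount to a Boolean combination of inequalities $|Q|\leq|Q'|$ between polynomials in the parameters. Finitely many polynomials attain their Gauss norms at general parameters, so the claim follows.

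For general parameters, we moreover have $\mathrm{dist}(a,S)\geq r$, and $\wt F_1,\ldots,\wt F_n$ generate a reduction of $\wt I_m$ at the origin. Since $\mcO$ is henselian, the local ring of $\mcO[z]/(F_1,\ldots,F_n)$ at that point is then free of rank $e(\wt I_m)$ over $\mcO$. So $Z_n\cap U^n(1)$ has degree $e(\wt I_m)$. Each $x\in S$ occurs in it with multiplicity $\geq m^n$ and has $w(x)=0$.

We now choose such parameters one after the other. First choose $\alpha$ with $\varphi(a)\geq-N(T,x_0,r)-\eps$, using Cor. \ref{cor:potential} (2). Then choose $b_1,\ldots,b_n$ in this order, each $b_j$ being general in the sense of Step 3 for the components of $C_j$, for $P=P_j$ and for $i=n+1-j$. This is possible because $C_j$ depends only on the earlier choices. On the cycle $C_j$, the divisor of $P_j$ is $Z_{j-1}$ and that of $F_j$ is $Z_j$. As $Z_0=\{a\}$, combining the $n$ inequalities \eqref{eq:blocki} with small enough $\eps'$ yields
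$$w(a)^{n+1}\ \leq\ \frac1m+(n+1)!\,\big(c\log(1/r)\big)^nM\ \frac{e(\wt I_m)-|S|m^n}{m^n}.$$
By \eqref{eq:volume}, $w(a)\leq\eps$ for large $m$. Then
$$\frac cm\log\|I_m\|_{x_0,r}\geq u(a)\geq\varphi(a)-2\eps\geq-N(T,x_0,r)-3\eps,$$
and the proof is complete.
\end{proof}

\subsection{Fixed Vanishing Orders}
We use the following case of \cite[Thm.~B]{Mur}, which builds on \cite{ELS,HH,MS}. If $I$ is a radical ideal in a regular noetherian ring and all its minimal primes have height $n$, then its symbolic powers satisfy
\begin{equation}\label{eq:murayama}
I^{(j(m+n-1))}\subseteq\big(I^{(m)}\big)^j,\qquad j,m\geq1.
\end{equation}

\begin{lem}\label{lem:symbolic}
In $\mcO[z_1,\ldots,z_n]$, we have $I_{j(m+n-1)}\subseteq I_m^j$.
\end{lem}
\begin{proof}
Let $f\in I_{j(m+n-1)}$, and let $A_0\subset\mcO$ be the ring generated by the coefficients of $f$ and the coordinates of $S$. By de Jong's theorem \cite{dJ}, $\operatorname{Spec}A_0$ has a proper regular alteration. Its function field embeds into $k$ over $A_0$. The valuative criterion then provides a regular noetherian local ring $A$ with $A_0\subseteq A\subseteq\mcO$. The prime ideals $(z-x)\subset A[z]$, $x\in S$, are generated by regular sequences of length $n$. So the $i$-th symbolic power of their intersection is $I_i\cap A[z]$, and \eqref{eq:murayama} shows $f\in I_m^j$.
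\end{proof}

\begin{thm}\label{thm:bombieri}
Let $T$ be a numerical current of dimension $p<n$ on $U^n(R)$. Let $c>0$ and $E=\{x\in U^n(1)(k)\mid\nu(T,x)\geq c\}$. For all $m\geq1$, $x_0\in U^n(1)(k)$, $r<1$ and $\eps>0$, there is some $f\in\mcO[\![z]\!]$ that vanishes to order $\geq m$ on $E$ and satisfies
$$\log\|f\|_{x_0,r}\ \geq\ -\frac{m+p}{c}\,N(T,x_0,r)-\eps .$$
\end{thm}
\begin{proof}
We may assume $x_0=0$ and $E\neq\emptyset$. Put $\beta=(m+p)N(T,0,r)/c$ and let $(L,\ell,T')$ be as in Prop. \ref{prop:projection}. Let $S\subseteq E$ be finite and nonempty. Apply Prop. \ref{prop:schwarz} to $T'$, $\ell(S)$ and all $c'<c$. Together with Lem. \ref{lem:symbolic} in $p+1$ variables, this gives $\log\|I_m(\ell(S))\|_{0,r}\geq-\beta$. Pullback along $\ell$ preserves $\|\cdot\|_{0,r}$ and does not decrease vanishing orders. Moreover, the formation of $I_m(S)$ commutes with the flat extension $\mcO\to\mcO_L$. Hence
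$$\log\|I_m(S)\|_{0,r}\geq-\beta .$$
So there are $f_S\in I_m(S)$ and a multi-index $\alpha$ such that the $\alpha$-th coefficient of $f_S$ has absolute value at least $\kappa_\alpha=r^{-|\alpha|}e^{-\beta-\eps/2}$. Only finitely many $\alpha$ have $\kappa_\alpha\leq1$. As the sets $S$ are directed, a single $\alpha$ works for all of them.

The space of power series with bounded coefficients is the dual of the Banach space $c_0(\mathbb N^n)$ of null sequences. Every Taylor coefficient at a point of $U^n(1)(k)$ is given by an element of $c_0(\mathbb N^n)$. Let $J$ be the closed span of the Taylor coefficients of order $<m$ at points of $E$. Pairing with the $f_S$ shows that the basis vector $e_\alpha$ has distance $\geq\kappa_\alpha$ from $J$. The quotient $c_0(\mathbb N^n)/J$ is of countable type, so the Hahn--Banach theorem holds for it up to any factor $>1$, cf. \cite[Thm.~3.16]{vR}. We obtain a functional $f$ of norm $\leq1$ that vanishes on $J$ and satisfies $|f(e_\alpha)|\geq e^{-\eps/2}\kappa_\alpha$. This is the required power series.
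\end{proof}

\section{The Structure of Closed Positive Currents}

In this section, $X$ is a Hausdorff $k$-analytic space with $\partial X=\emptyset$, and $T$ is a closed weakly positive current of bidimension $(p,p)$ on $X$.

\subsection{Analyticity}

\begin{thm}\label{thm:siu}
For every $c>0$, there is a unique Zariski closed subset $E_c(T)\subseteq X$ whose $k$-points are those with $\nu(T,x)\geq c$. It has dimension $\leq p$.
\end{thm}
\begin{proof}
A reduced closed subspace is determined by its $k$-points, so the statement is local. We may thus assume that $X=U^n(R)$ with $n>p$, and prove it on $U^n(1)$. Let $E$ be as in Thm. \ref{thm:bombieri} and let $x_0\in U^n(1)(k)$ satisfy $\nu(T,x_0)<c$. Choose first $m$ large and then $r$ small such that
$$\frac{m+p}{c}\,N(T,x_0,r)<m\log(1/r).$$
Thm. \ref{thm:bombieri} provides some $f\in\mcO[\![z]\!]$ that vanishes to order $\geq m$ on $E$ and has $\|f\|_{x_0,r}>r^m$. The latter forces $f$ to have order $<m$ in $x_0$. So some Hasse derivative of $f$ vanishes on $E$ but not in $x_0$. It follows that $E$ is the set of common zeros in $U^n(1)(k)$ of a family of analytic functions. This family generates a coherent ideal because affinoid algebras are noetherian.

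Assume that $E_c(T)$ has a component of dimension $>p$, and let $Y$ be a polydisc in its smooth locus. Let $(L,\ell,T')$ be as in Prop. \ref{prop:projection}. By Thm. \ref{thm:bombieri} for $T'$, there is a nonzero function $f$ on $U^{p+1}_L(1)$ that vanishes on $\ell(Y(k))$. Then $f\circ\ell$ vanishes on $Y_L$. But the entries of $\ell$ are algebraically independent over $k$, so $\ell|_{Y_L}$ is a submersion in every $k$-point. This contradicts $f\neq0$.
\end{proof}

\subsection{Decomposition}

\begin{prop}\label{prop:mass}
\begin{enumerate}
\item Let $Z_1,\ldots,Z_l$ be distinct irreducible Zariski closed subsets of dimension $p$, and assume $\nu(T,\cdot)\geq\lambda_j\geq 0$ on $Z_j(k)$. Then $T-\sum\lambda_j\delta_{Z_j}$ is weakly positive.
\item Assume that $\Supp T$ lies in a Zariski closed subset $Z$ of dimension $\leq p$, and that $\dim E_c(T)<p$ for all $c>0$. Then $T$ vanishes on elementary forms.
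\end{enumerate}
\end{prop}
\begin{proof}
The case $p=0$ is clear, so let $p\geq1$. In (1), put $Z=\bigcup Z_j$. We give $Z$ its reduced structure.

\emph{Step 1. Reduction to atoms.} An elementary form is a positive multiple of $\chi\,(d'd''\sum x_i^2)^p$. On compact sets, $\sum x_i^2$ is a uniform limit of maxima of affine functions with rational slopes. We may choose their constant terms in $\log|k^\times|$ such that at most $p+1$ of them attain the maximum in any point. Up to a positive factor and a summand $\log|f_0|$ with $f_0$ invertible, such a maximum is locally of the form
$$H=\log\max\{|f_1|,\ldots,|f_p|,1\}.$$
So it suffices to prove $T(H^p)\geq\sum\lambda_j\delta_{Z_j}(H^p)$ in case (1), and $T(H^p)=0$ in case (2). We may assume that $X=U$ is a polydisc, that the $f_i$ are linear forms, and that the ideal of $Z$ is generated by a tuple $e$ of power series that converge on the closed polydisc and have $|e|\leq1$.

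Let $\eta\in\mbA^{p,\mathrm{an}}$ be the Gauss point. All these measures are supported on $f^{-1}(\eta)$. Indeed, they are supported on $\{|f_1|=\ldots=|f_p|=1\}$ by Lem. \ref{lem:basic} (4), and smooth $(p,p)$-forms on $\mathbb G_m^p$ are supported on its skeleton. A point $\xi\in Z\cap f^{-1}(\eta)$ lies on no Zariski closed subset of dimension $<p$, and $f|_Z$ is finite flat near $\xi$, cf. \cite[Lem.~3.3]{Mih}. Fix such a point. Adding small general linear forms to the $f_i$ does not change $H$ and makes $f|_Z$ \'etale in $\xi$. Let $d$ be its local degree. By the definition of the integral in \cite{CLD}, the measure $\delta_Z(H^p)$ is discrete with mass $d$ in $\xi$. It remains to estimate $T(H^p)(\{\xi\})$.

\emph{Step 2. Specialization.} Let $\chi\geq0$ lie in $\mcD_c$. Let $V$ be a small neighborhood of $\xi$ in $Z$ that is finite \'etale of degree $d$ over a neighborhood of $\eta$. For general $b\in\mcO^p$, the fiber $V\cap f^{-1}(b)$ consists of $d$ points $x$. Some $(n\times n)$-minor of the Jacobian of $(f,e)$ is bounded below on $V$. By Taylor expansion, there are hence $s,\kappa>0$, independent of $b$, such that
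$$|(f-b,e)(z)|\geq\kappa|z-x|\qquad\text{on }D(x,s).$$
In particular, these $d$ polydiscs are disjoint. We take $s$ so small that $\chi$ is constant on each of them. Fix $s'<s$ and a small $r<\min\{1,\kappa s'\}$, and put
$$H_b=\log\max\{|f-b|,|e|,r\}.$$
Then $0\leq H-H_b\leq\log(1/r)$, and $H=H_b$ outside the open set $\{|f-b|<1\}$, on which $H=0$. Therefore
\begin{equation}\label{eq:specialization}
\int\chi\,T(H^p)-\int\chi\,T(H_b^p)=\int(H-H_b)\,T(\chi,H_b^{p-1}).
\end{equation}
Write $\chi=\chi_1-\chi_2$ with $\chi_i\in\mcP$, and put $T'=T(\chi_1+\chi_2,-)$. For every $\theta>0$, the absolute value of \eqref{eq:specialization} is at most
$$C\theta+C\capa_{T'}\big(\Supp\chi\cap\{|f-b|\leq\exp(-\theta)\}\big),$$
where $C$ is independent of $b$ and $\theta$. Choose $b$ at random from a large grid, and apply Lem. \ref{lem:random} to $T'$ and the $p$ functions $u_j=\max\{\log|f_j-b_j|,-\theta\}$, with $v_j=(\log|f_j|)_+$. It shows that \eqref{eq:specialization} is arbitrarily small for suitable general $b$.

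\emph{Step 3. Conclusion.} In case (1), let $Z_j$ be the component through $\xi$. By Lem. \ref{lem:comparison}, $T(H_b^p)$ has mass $\geq\lambda_j$ on each $D(x,s')$. So $\int\chi\,T(H^p)\geq\lambda_jd\inf_V\chi$. As $V$ and $\chi$ were arbitrary, $T(H^p)(\{\xi\})\geq\lambda_jd$.

In case (2), fix $c>0$. Since $\xi\notin E_c(T)$, we may choose $V$ disjoint from $E_c(T)$. Then choose $\chi$ with $\Supp\chi\cap Z\subseteq V$ and with its maximum in $\xi$. The functions $e$ vanish on $\Supp T$. By Lem. \ref{lem:basic} (1) and (4), $T(H_b^p)$ is thus supported on $Z\cap\{|f-b|\leq r\}$. By the inverse function theorem, the part of this set in $V$ consists of $d$ polydiscs with coordinates $f-b$, one around each $x$. The mass on each of them does not change when decreasing $r$, so it equals $\nu(T,x)<c$. Hence $T(H^p)(\{\xi\})\leq cd$ for all $c>0$.
\end{proof}

\begin{thm}\label{thm:decomposition}
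For an irreducible Zariski closed subset $Z\subseteq X$ of dimension $p$, put $\lambda_Z=\inf_{x\in Z(k)}\nu(T,x)$. The series $\sum_Z\lambda_Z\delta_Z$ converges weakly, and
$$T_0=T-\sum_Z\lambda_Z\delta_Z$$
is closed and weakly positive with $\dim E_c(T_0)<p$ for all $c>0$. No other family of nonnegative coefficients has these properties.
\end{thm}
\begin{proof}
Those $Z$ with $\lambda_Z\geq c$ are irreducible components of $E_c(T)$ by Thm. \ref{thm:siu}, so the series is locally countable. By Prop. \ref{prop:mass} (1), its partial sums are bounded by $T$ on elementary forms. The Cauchy--Schwarz inequality bounds the integral of any $\chi\,d'x_I\wedge d''x_J$ over $Z$ in terms of $\sup|\chi|$ and the integrals of two elementary forms. So the series converges absolutely to a closed current, and $T_0$ is closed and weakly positive.

Note that $\nu(\delta_Z,x)=1$ in smooth points $x$ of $Z$. If $E_c(T_0)$ contained some $Z$ of dimension $p$, then $\nu(T,\cdot)\geq\lambda_Z+c$ would hold on the smooth $k$-points of $Z$. By Thm. \ref{thm:siu}, it would hold on all of $Z(k)$, contradicting the definition of $\lambda_Z$. The same argument shows $\lambda'_Z\leq\lambda_Z$ for any second decomposition $T=\sum\lambda'_Z\delta_Z+T_0'$. If $c=\lambda_Z-\lambda_Z'$ were positive for some $Z$, then $E_c(T_0')$ would contain $Z$. This proves uniqueness.
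\end{proof}

For the last statement, we assume that $T$ is \emph{positive} in the sense of \cite{CLD}. In every chart $x_i=\log|f_i|$, $1\leq i\leq r$, it then defines a positive semidefinite quadratic form on $\bigwedge^p\mbR^r$ with values in measures, and these quadratic forms determine $T$.

\begin{cor}\label{cor:king}
For a closed positive current $T$ of bidimension $(p,p)$, the following are equivalent.
\begin{enumerate}
\item $T=\delta_Y$ for a locally finite effective $p$-cycle $Y$ with real coefficients.
\item Locally on $X$, there is some $c>0$ such that the $k$-points with $\nu(T,x)\geq c$ are dense in $\Supp T$.
\item Locally on $X$, the support of $T$ lies in a Zariski closed subset of dimension $\leq p$.
\end{enumerate}
\end{cor}
\begin{proof}
The smooth $k$-points of a cycle are dense in its support, so (1) implies (2). By Thm. \ref{thm:siu}, (2) implies (3). Assume (3). Then $Y=\sum\lambda_ZZ$ is locally finite, and $T_0$ vanishes on elementary forms by Prop. \ref{prop:mass} (2). So the quadratic forms of $T$ and $\delta_Y$ agree on decomposable vectors. In particular, they have the same trace measure, and we consider their densities with respect to it. At almost every point, the density of $\delta_Y$ is the square of a decomposable linear form, namely that of the tangent space of a skeleton. For a suitable basis of $\mbR^r$, it thus has a single nonzero diagonal entry in the induced basis of $\bigwedge^p\mbR^r$. The density of $T$ has the same diagonal and is semidefinite, so the two coincide. Hence $T=\delta_Y$.
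\end{proof}

\end{document}
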